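\documentclass[11pt]{article}
\usepackage{geometry,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Kb}{\mathbb{K}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{sp}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}

\title{Strong large $N$ limit of the Yang--Mills measure\\ on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional Yang--Mills measure on a closed surface of non-positive Euler characteristic, orientable or not, for all four series of classical groups. We prove that every Wilson loop of a map is within $O(1/N)$ of the master field in every $L^p$, which is the optimal rate. We then prove strong convergence: the operator norm of any polynomial in the holonomies converges almost surely. Both results also hold in zero area, so that Atiyah--Bott--Goldman random representations of a surface group converge strongly to the regular representation. Convergence in probability of traces and norms extends to all rectifiable loops.
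\end{abstract}

\section{Introduction}

The Yang--Mills measure attaches a random element of a compact matrix group to each loop of a surface. The normalised traces of these matrices are the Wilson loops. Singer \cite{Sin} predicted that they become deterministic when the size $N$ of the group grows, and called their limit the master field.

The prediction was confirmed on the plane in \cite{Xu,AS,Lev}, and on the sphere for $\U(N)$ in \cite{DN}. On orientable surfaces of positive genus, Dahlqvist and Lemoine \cite{DL1} proved it for all classical groups when the loop lies in a disc or is a power of a simple loop. In \cite{DL2} they settled the torus and conjectured a general formula: the limit vanishes on non-contractible loops, and is otherwise the planar master field of the lift to the universal cover. In zero area the model becomes the Atiyah--Bott--Goldman measure, for which Magee \cite{M1,M2} obtained the expansion and the limit of expected traces in $\SU(N)$. Building on these works, Dahlqvist \cite{Dah} recently proved the conjecture for $\U(N)$ and $\SU(N)$ on orientable surfaces. His theorem, which gives convergence of traces in probability, is the strongest previous result known to us.

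We go beyond it in three directions. First, we treat all classical groups and all closed surfaces with $\chi(\Sigma)\le0$, including the non-orientable ones. Second, Theorem \ref{thm:trace} gives the optimal rate in every $L^p$, and an expansion to all orders. Third, Theorem \ref{thm:norm} gives convergence of operator norms. Strong convergence was known for Haar matrices \cite{CM}, for unitary Brownian motion \cite{CDK}, for certain representations of surface groups that factor through free groups \cite{LM}, and for their uniform permutation representations \cite{MPvH}. To our knowledge it is new for the Yang--Mills measure on closed surfaces and for the Atiyah--Bott--Goldman measure. The sphere and the projective plane belong to a different regime, and we prove nothing about them.

The limit is identified by an induction based on Goldman's twist flows \cite{Gol}. This replaces both the Makeenko--Migdal equations and the Euler characteristic estimates of \cite{M2,Dah}. Several other ingredients are borrowed. Truncating the character expansion goes back to \cite{M1}. The use of Markov's inequality is the polynomial method of \cite{CGTvH}, which was applied to surface groups in \cite{MPvH}. The idea of playing the orthogonal series against the symplectic one comes from \cite{CGvH}.

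Section \ref{sec:setup} states the results and sketches the argument. Section \ref{sec:exp} establishes an effective expansion in $1/N$. Section \ref{sec:proof} identifies the limit and proves the main theorems.

\section{Setup and statement of results}\label{sec:setup}

\subsection{Heat kernel on classical groups}

Let $G\subset\U(n)$ be one of $\U(N)$, $\SU(N)$, $\SO(N)$, with $n=N$, or $\Sp(N)$, with $n=2N$. Write $\tr$ for the normalised trace, and put
\[
\zeta=-1/n\ \text{ for }\Sp(N),\qquad \zeta=1/n\ \text{ otherwise.}
\]
The Lie algebra carries the inner product $n\Tr(\xi^*\xi')$ in the two unitary series, and half of it in the other two. The heat kernel is $p_t=\sum_{\la\in\widehat G}e^{-tc_\la/2}d_\la\chi_\la$. Here $c_\la=\frac1n\la\cdot(\la+2\rho)$, where $2\rho$ is the sum of the positive roots and, for $\SU(N)$, the weight $\la$ is centred. These are the Casimir numbers of \cite{DL1}.

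We say that a quantity depending on $G$ has a \emph{symmetric expansion} if, along each series, it equals $\sum_{0\le j<m}\omega_j\zeta^j+O(n^{-m})$ for every $m$, and moreover:
\begin{itemize}
\item the coefficients $\omega_j$ are the same for $\SO$ and $\Sp$;
\item the odd coefficients vanish for $\U$ and $\SU$.
\end{itemize}

\subsection{Maps and the Yang--Mills measure}

Let $\Sigma$ be a closed connected surface with $\chi(\Sigma)=2-k\le0$ and fundamental group $\Gamma$. Let $M$ be a map on $\Sigma$, that is, a finite embedded graph whose faces are discs. Give its faces areas $a_1,\dots,a_f>0$, with sum $T$. A \emph{lasso} around a face is a based loop conjugate to the boundary of that face, in either direction.

The group $\Lb$ of reduced based loops of $M$ is the fundamental group of $\Sigma$ punctured once in each face. It therefore has a presentation
\[
\Lb=\langle x_1,\dots,x_k,y_1,\dots,y_f\mid R\rangle,\qquad R=x_1x_2x_1^{-\sigma}x_2^{-1}S,
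\]
in which $y_i$ is a lasso around the $i$-th face, and
\[
\begin{array}{lll}
\sigma=1,& S=[x_3,x_4]\cdots[x_{k-1},x_k]\,y_1\cdots y_f&\text{if $\Sigma$ is orientable,}\\
\sigma=-1,& S=x_3^2\cdots x_k^2\,y_1\cdots y_f&\text{otherwise.}
\end{array}
\]
Independent Haar variables on the edges define a random homomorphism $H:\Lb\to G$. Any free basis of $\Lb$ then has independent Haar holonomies, since Nielsen moves preserve this property. The \emph{Yang--Mills measure} $\PP$ has density $Z^{-1}\prod_ip_{a_i}(H_{y_i})$ with respect to this law. The Wilson loops are $W_\ell=\tr H_\ell$. We often write a word in place of its holonomy.

Let $\PP_0$ be the measure on $G^{k+f}$ under which all coordinates are independent, the $x_i$ are Haar distributed, and $y_i$ has density $p_{a_i}$. Integrating first in $y_f$ shows that, for continuous $F$,
\begin{equation}\label{eq:cond}
Z\,\E[F]=\lim_{t\downarrow0}\E_0[p_t(R)F].
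\end{equation}

We also allow the \emph{zero area case}, in which $f=0$, $T=0$, $k\ge3$ and $G\ne\U(N)$. There $\Lb=\Gamma$, and \eqref{eq:cond} is the definition of $Z$ and $\PP$. The limit exists for large $N$, see \eqref{eq:char}, and is carried by $\mathrm{Hom}(\Gamma,G)$. For orientable $\Sigma$ it induces the normalised Atiyah--Bott--Goldman volume on the moduli space \cite{Sen}.

\subsection{Master fields and main results}

On a finite planar map, the Yang--Mills measure is defined by the same density, taken over the bounded faces. A basis of the loop group made of one lasso per bounded face thus has independent holonomies. As $N\to\infty$ they become free \cite{Voi}. A lasso of area $t$ acquires the law $\nu_t$ of free unitary Brownian motion, whose mean is $e^{-t/2}$ \cite{Bia}. The limiting trace is the planar master field \cite{Lev}, and it is consistent under inclusion of maps.

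The universal cover of $\Sigma$ is a plane, and $\Kb=\ker(\Lb\to\Gamma)$ is the loop group of the lifted map $\widetilde M$. Define
\[
\Phi(\ell)=\begin{cases}\text{the planar master field of the lift of }\ell&\text{if }\ell\in\Kb,\\0&\text{otherwise.}\end{cases}
\]
The planar master field is invariant under deck transformations, so $\Phi$ is a tracial state on $\C[\Lb]$. Let $\mathcal A$ be the $C^*$-algebra of its GNS representation, on which $\Phi$ is faithful. In zero area, $\mathcal A=C^*_r(\Gamma)$. For $X=\sum_iA_i\otimes\ell_i\in M_d(\C)\otimes\C[\Lb]$, put $X_N=\sum_iA_i\otimes H_{\ell_i}$. The norm and spectrum of $X$ are taken in $M_d(\mathcal A)$.

The next two theorems hold for every $\Sigma$ and $M$ as above and every series of classical groups, as well as in the zero area case.

\begin{thm}\label{thm:trace}
For every $\ell\in\Lb$ and $p<\infty$,
\[
\E\big[|W_\ell-\Phi(\ell)|^p\big]^{1/p}\le C/N,
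\]
where $C$ is independent of $N$ and depends on the areas only through $T$. Moreover, every moment $\E[W_{\ell_1}\cdots W_{\ell_s}]$ has a symmetric expansion.
\end{thm}

\begin{rmk}
The rate cannot be improved. For orientable $\Sigma$, the density of $x_1$ is $Z^{-1}\sum_\la d_\la^{2-k}e^{-Tc_\la/2}|\chi_\la|^2\ge Z^{-1}$ \cite{DL1}. Hence $\E|W_{x_1}|^2\ge Z^{-1}n^{-2}$, and $Z$ is bounded.
\end{rmk}

\begin{thm}\label{thm:norm}
If $X\in M_d(\C)\otimes\C[\Lb]$ is self-adjoint, then for all $\ve,A>0$,
\[
\PP\big(\spec(X_N)\not\subset\spec(X)+(-\ve,\ve)\big)=O(N^{-A}).
\]
For arbitrary $X$, and any coupling of the different values of $N$, $\|X_N\|\to\|X\|$ almost surely.
\end{thm}

\begin{coro}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least two. Atiyah--Bott--Goldman random representations of $\Gamma$ in $\SU(N)$, $\SO(N)$ or $\Sp(N)$ almost surely converge strongly to the regular representation.
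\end{coro}

Now give $\Sigma$ a Riemannian metric. L\'evy \cite{Lev2} constructed the Yang--Mills holonomy field on all rectifiable paths. It is continuous in probability for \emph{convergence with fixed endpoints}, meaning uniform convergence together with convergence of lengths, the endpoints being kept fixed. The planar master field is defined and continuous in the same sense \cite{Lev}, so our definition of $\Phi$ applies to rectifiable loops.

\begin{thm}\label{thm:cont}
Let $\Sigma$ be a closed connected Riemannian surface with $\chi(\Sigma)\le0$, and fix a series of classical groups. For every rectifiable loop, $W_\ell\to\Phi(\ell)$ in probability. If $X=\sum_iA_i\otimes\ell_i$ is a finite sum over rectifiable loops with a common base point, then
\[
\|X_N\|\to\|X\|:=\lim_{p\to\infty}(\tr\otimes\Phi)\big((X^*X)^p\big)^{1/2p}\quad\text{in probability.}
\]
\end{thm}

\subsubsection{Idea of proof}

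Cut $\Sigma$ along the simple loop $x_1$. Loops that do not cross it are handled by comparison with $\PP_0$, in the spirit of \cite{DL1}.

Multiplying $x_2$ on the right by a function of $x_1$ preserves the measure. This gives a linear relation between a loop with $m$ crossings and the loops obtained by inserting high powers of $x_1$ at two of them. Those two crossings split the loop into two arcs. We average over the power and apply Cauchy--Schwarz to the arc with fewer crossings. This doubles that arc, and still leaves at most $m-2$ crossings, so an induction closes.

The quantitative results come from parity. A non-negative quantity with a symmetric expansion can only decay like an even power of $1/n$. Any gain $o(1)$ is therefore a gain $O(n^{-2})$, and this can be iterated.

\section{Asymptotics of partition functions with Wilson loops}\label{sec:exp}

In this section, the positive constants $c,C$ and $n_0$ depend only on $k,f,T$ unless stated otherwise, and $n\ge n_0$. A \emph{monomial} is a product $\Psi=\prod_i\tr(w_i)$, where the $w_i$ are words in the letters $x_j^{\pm1},y_j^{\pm1}$. Its \emph{length} is the total number of letters. The symbol $L\ge1$ denotes a bound on the length.

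\subsection{Character decomposition}

For a highest weight $\la$, put $j(\la)=\la_{\lceil n/2\rceil}$ in the unitary series and $j(\la)=0$ otherwise. The \emph{size} of $\la$ is $|\la|=\sum_i|\la_i-j(\la)|$.

\begin{lem}\label{lem:tail}
We have $c_\la\ge|\la|/3$, and also $c_\la\ge j(\la)^2/2$ for $\U(N)$. For $0\le K\le n$,
\[
\sum_{|\la|\ge K}d_\la^{2-k}e^{-Tc_\la/4}\le Ce^{-cK}.
\]
\end{lem}

\begin{proof}
Put $m_i=|\la_i-j(\la)|$. In the unitary series, consider the roots $e_a-e_b$ with $a\le\lceil n/2\rceil<b$. In the other series, choose for each $a<b$ a suitable one of $e_a\pm e_b$. In all cases we get positive roots $\alpha$ with $\la\cdot\alpha=m_a+m_b$ and $\rho\cdot\alpha\le n$, and each index occurs in at least $n/3$ of them. Hence $c_\la\ge\frac1n\la\cdot2\rho\ge|\la|/3$. Weyl's dimension formula gives
\[
\log d_\la\ge\frac n6\sum_i\log\Big(1+\frac{m_i}n\Big)\ge\frac n6\log\Big(1+\frac{|\la|}n\Big)\ge c\min(|\la|,n).
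\]
For $\U(N)$ we also have $c_\la\ge\frac1n\sum_i\la_i^2\ge j(\la)^2/2$.

If $T>0$, the sum in the statement is at most $e^{-TK/24}\sum_\la e^{-Tc_\la/8}$. The last sum is a genus one partition function, and it converges as $N\to\infty$ by \cite[Section 3]{DL1}.

If $T=0$, then $k\ge3$ and it suffices to use the following fact, valid for $G\ne\U(N)$:
\begin{equation}\label{eq:zeta}
\sum_\la d_\la^{-1/2}\longrightarrow1 .
\end{equation}
We recall the argument, after \cite{GLM}. Let $r$ be the rank and $l_1,\dots,l_r$ the coordinates of $\la$ on the fundamental weights. A segment of $h$ nodes of the Dynkin diagram defines a coroot. Its factor in Weyl's formula is the mean of the $1+l_i$ over the segment, which is at least $\prod(1+l_i)^{1/h}$. Each node $i$ lies on a path of $r'\ge r-1$ nodes, at some position $\bar\imath\ge1$ counted from the nearer end. Thus $d_\la\ge\prod_i(1+l_i)^{v_i}$, with
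\[
v_i\ge\sum_{h\le r'/2}\frac{\min(h,\bar\imath)}h\ge\max\big(\log(r'/2),\,\bar\imath-1\big).
\]
Each value of $\bar\imath$ occurs at most three times. So $\sum_\la d_\la^{-1/2}\le\exp(C\sum_i2^{-v_i/2})\to1$.
\end{proof}

Set $J_\la(F)=d_\la\E_0[\chi_\la(R)F]$.

\begin{lem}\label{lem:J}
If $F$ is a product of at most $L$ entries of the matrices $x_i^{\pm1},y_i^{\pm1}$, then
\[
|J_\la(F)|\le n^Le^{TL^2}d_\la^{2-k}e^{-Tc_\la/4}.
\]
For a monomial of length at most $L$, the same bound holds with $n^{2L}$ in place of $n^L$.
\end{lem}

\begin{proof}
The function $F$ is a product of one function $\psi$ of each generator. Each $\psi$ is a matrix entry of a tensor product $\pi$ of copies of $\C^n$ and its dual, and the product of the dimensions of the $\pi$ is at most $n^L$. By independence, $\E_0[\la(R)F]$ is a product of operators, one for each $y_i$, each square, and each block of four letters in $R$. We bound their norms.

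The Casimir operator of $\pi$ is at most $2L^2$. By the triangle inequality, that of $\la\otimes\pi$ is at least $c_\la/2-2L^2$. Hence $\|\E_0[\la(y_i)\psi(y_i)]\|\le e^{a_iL^2-a_ic_\la/4}$.

Next let $\mu\in\{\la,\bar\la\}$. The Haar integral of $\la\otimes\mu\otimes\pi$ is the projection on invariant vectors. By Schur's lemma, a unit invariant vector is $d_\la^{-1/2}$ times an isometry $\bar\mu\to\la\otimes\pi$. In particular, the invariants have dimension at most $\dim\pi$. It follows that
\[
\int\la(x)_{ab}\,\mu(x)_{a'b'}\,\psi(x)\,dx=d_\la^{-1}\sum_{s\le\dim\pi}(A_s)_{aa'}(B_s)_{bb'},\qquad\|A_s\|,\|B_s\|\le1 .
\]
Insert this formula in the blocks $x^2$, $xx'x^{-1}x'^{-1}$ and $xx'xx'^{-1}$, with primes marking the matrices that come from $x'$. The summands are respectively
\[
AB,\qquad AB'^tB^tA',\qquad AB'B^tA',
\]
all of norm at most one. So each $x_i$ costs at most a factor $\dim\pi/d_\la$. Taking the trace and multiplying by $d_\la$ gives the first claim. For the second, expand the traces into at most $n^L$ products of entries.
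\end{proof}

These two lemmas let us pass to the limit in \eqref{eq:cond} term by term. For every polynomial $F$ in the entries,
\begin{equation}\label{eq:char}
Z\,\E[F]=\sum_\la J_\la(F).
\end{equation}
This also proves that the zero area measure exists.

For $F=1$ we recover the classical formula $Z=\sum_\la\iota_\la d_\la^{2-k}e^{-Tc_\la/2}$. Here $\iota_\la=1$ if $\Sigma$ is orientable, and otherwise $\iota_\la$ is the $k$-th power of the Frobenius--Schur indicator. We have $1/2\le Z\le C$. The upper bound is Lemma \ref{lem:tail}. For even $k$, all terms are non-negative and the trivial one is $1$. For odd $k$, use \eqref{eq:zeta}, noting that distinct self-dual representations of $\U(N)$ remain distinct on $\SU(N)$.

\subsection{Dependence on the size of the group}

A \emph{symmetric family} consists of three functions of $z$: an even one for $\U$, an even one for $\SU$, and a single one shared by $\SO$ and $\Sp$.

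\begin{lem}\label{lem:hol}
Let $\Psi$ be a monomial of length at most $L$. There is a symmetric family $\phi_\Psi$, holomorphic and bounded by $e^{CL^2}$ on $|z|\le cL^{-2}$, such that $\E_0[\Psi]=\phi_\Psi(\zeta)$ whenever $\zeta$ lies in this disc. The value $\phi_\Psi(0)$ does not depend on the series.
\end{lem}

\begin{proof}
Let $\xi$ run over an orthonormal basis of the Lie algebra, and let $A,B\in G$. The standard Casimir identities (see \cite{Lev}) read
\begin{align*}
\sum_\xi\tr(\xi A\xi B)&=-\tr A\tr B+\delta\zeta\tr(A^{-1}B)+\delta'\zeta^2\tr(AB),\\
\sum_\xi\tr(\xi A)\tr(\xi B)&=\zeta^2\big(-\tr(AB)+\delta\tr(A^{-1}B)+\delta'\tr A\tr B\big).
\end{align*}
Here $\delta=1$ for $\SO$ and $\Sp$, $\delta'=1$ for $\SU$, and both are zero otherwise.

We work in the formal span of monomials of length at most $L$. Suppose that a generator $x$ and its inverse occur $L_x$ times in total in $\Psi$. The Laplacian in $x$ is then
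\[
\Delta_x\Psi=-L_x\Psi+(B_0+\zeta B_1+\zeta^2B_2)\Psi,
\]
where each $B_i\Psi$ is a signed sum of at most $2L_x^2$ monomials. The operator $B_1$ vanishes for $\U$ and $\SU$. The operator $B_0$ is the same for all series. Up to sign, it performs the cuts
\[
\tr(x^{\pm1}Ax^{\pm1}B)\mapsto\tr(x^{\pm1}A)\tr(x^{\pm1}B),\qquad\tr(xAx^{-1}B)\mapsto\tr A\tr B .
\]
We make no other cancellation of letters. Let $h(\Psi)\in[0,L]$ be $L_x$ minus the number of factors containing $x^{\pm1}$. Then $B_0$ lowers $h$ by at least one, while $B_1$ and $B_2$ raise it by at most one.

Let $\Pi$ be the projection on monomials with $L_x=0$. Define $Q(z)$ to be zero on those monomials, and $L_x^{-1}(B_0+zB_1+z^2B_2)$ on the others. Since $\int\Delta_x\Psi\,dx=0$, we have
\[
\int\Psi\,dx=\Pi\Psi+\int Q(\zeta)\Psi\,dx .
\]
For the $\ell^1$ norm with weights $(8L)^{h}$, we have $\|Q(z)\|\le\frac14+32L^2|z|$. This is at most $\frac12$ when $|z|\le(128L^2)^{-1}$. Monomials are bounded by one as functions, so iteration gives $\int\Psi\,dx=\Pi(1-Q(\zeta))^{-1}\Psi$. The operator $\Pi(1-Q(z))^{-1}$ is holomorphic in $z$, and its unweighted $\ell^1$ norm is at most $2(8L)^L$.

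To integrate $y_i$, apply $\exp(a_i\Delta_{y_i}/2)$ with $z$ in place of $\zeta$, then delete the letters $y_i^{\pm1}$. This operator is entire in $z$, with norm at most $e^{CL^2}$ for $|z|\le1$. Composing the $k+f$ operators proves the lemma.
\end{proof}

\begin{lem}\label{lem:shell}
Let $\Psi$ be as above, let $K\ge0$ and put $D=K+L$. There is a symmetric family $\phi^K_\Psi$, meromorphic on $|z|\le cD^{-2}$ with no pole outside $0$ and bounded by $e^{CD^2}$ on the boundary circle, such that
\[
\sum_{|\la|=K}J_\la(\Psi)=\phi_\Psi^K(\zeta)\qquad\text{whenever }|\zeta|\le cD^{-2}.
\]
\end{lem}

\begin{proof}
We may assume $K<n/4$. For $\SO$ and $\Sp$, the weights of size $K$ are the partitions of $K$. For $\SU$, they are the pairs $(\mu,\nu)$ of partitions of total size $K$. For $\U$, they are these pairs tensored with $\det^j$, $j\in\mathbb Z$.

We use the universal characters $o_\la$, $sp_\la$ and $s_{\mu,\nu}$ of \cite{KT,Koi}. They express the characters as polynomials, independent of $n$, in the variables $\mathsf p_m=\Tr(g^m)$. Their degree is at most $K$ when $\mathsf p_m$ has degree $|m|$. With a prime denoting transposition, they satisfy
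\[
o_\la(-\mathsf p)=(-1)^Ksp_{\la'}(\mathsf p),\qquad s_{\mu,\nu}(-\mathsf p)=(-1)^Ks_{\mu',\nu'}(\mathsf p).
\]
Both $o_\la$ and $s_{\mu,\nu}$ are determinants of order at most $K$. Each entry is a complete symmetric function of $g^{\pm1}$ or a difference of two. The coefficients of a complete symmetric function in the $\mathsf p_m$ are non-negative with sum at most one. Those of the determinants therefore have $\ell^1$ norm at most $2^KK!$.

Substitute $\mathsf p_m=z^{-1}$ in the dimension and $\mathsf p_m=z^{-1}\tr(R^m)$ in the character, using $o_\la$ for both $\SO$ and $\Sp$. Sum over the at most $C^K$ labels. Leaving aside the powers of $\det$, this writes $\sum d_\la\chi_\la(R)\Psi$ as a combination of monomials $\Psi'$ of length at most $CD$. The coefficients are polynomials in $z^{-1}$ of degree at most $2K$, evaluated at $z=\zeta$. By the displayed identities they form symmetric families. Lemma \ref{lem:hol} now settles every series except $\U$.

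For $\U(N)$ it remains to sum $\E_0[\det(R)^j\Psi']$ over $j$. If $\Sigma$ is non-orientable, the integrand is homogeneous of degree $2jn+O(D)$ under multiplication of $x_1$ by a scalar. Only $j=0$ then contributes.

If $\Sigma$ is orientable, then $\det R=\prod_i\det y_i$. Under $\PP_0$, the matrix $y_i$ is an $\SU(N)$ Brownian motion multiplied by $e^{\sqrt{-1}\,\theta_i/n}$, where $\theta_i$ is an independent centred Gaussian of variance $a_i$. Let $m_i$ be the exponent sum of $y_i$ in $\Psi'$. Then
\[
\sum_j\E_0[\det(R)^j\Psi']=\Theta\Big(\zeta\sum_ia_im_i\Big)\E_0[\Psi'],\qquad\Theta(s)=\sum_{j\in\mathbb Z}e^{-Tj^2/2-js}.
\]
The function $\Theta$ is entire and even, and its argument stays bounded on our disc.
\end{proof}

\subsection{Proof of the expansion}

The next lemma is the basic tool of the polynomial method \cite{CGTvH}.

\begin{lem}\label{lem:markov}
Let $P$ be a polynomial of degree at most $q$, and let $n_1\ge4q^2$ be a positive even integer. If $|P(1/n)|\le1$ for all even $n\ge n_1$, then $|P(z)|\le2e^{2q^2n_1|z|}$ on $\C$.
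\end{lem}

\begin{proof}
Let $B$ be the maximum of $|P|$ on $[0,1/n_1]$. Markov's inequality gives $|P^{(j)}|\le(2q^2n_1)^jB$ on this interval. Each point of it is within $n_1^{-2}$ of some $1/n$ with $n\ge n_1$ even. So $B\le1+2q^2B/n_1$, whence $B\le2$. Now sum the Taylor series at $0$.
\end{proof}

\begin{prop}\label{prop:exp}
Let $\Psi$ be a monomial of length at most $L$. Let $\omega_j(\Psi)$ be the sum over $K\ge0$ of the coefficients of $z^j$ in $\phi_\Psi^K$. This series converges, and for all $m\ge1$,
\[
\Big|Z\,\E[\Psi]-\sum_{0\le j<m}\omega_j(\Psi)\zeta^j\Big|\le e^{CL^2}\big(C(m+2L)\big)^{8(m+2L)}n^{-m}.
\]
In particular, $Z\,\E[\Psi]$ has a symmetric expansion.
\end{prop}

\begin{proof}
Put $g_K(z)=z^{2L}\phi_\Psi^K(z)$, $D=K+L$ and $A=Ce^{TL^2}$. Lemmas \ref{lem:tail} and \ref{lem:J} give $|g_K(1/n)|\le Ae^{-cK}$ for all $n\ge CD^2$. So the meromorphic function $g_K$ has no pole at $0$, and it is bounded by $e^{CD^2}$ on the disc of Lemma \ref{lem:shell}. On the disc of half the radius, a Taylor polynomial of degree $O(D^2)$ approximates it within $e^{-cK}$. Apply Lemma \ref{lem:markov} to this polynomial, with $n_1$ of order $D^4$. We obtain
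\[
|g_K(z)|\le CAe^{-cK}\qquad\text{for }|z|\le\varrho_K:=c(K+L)^{-8}.
\]
Cauchy's estimates show that the series $\omega_j(\Psi)$ converge.

Put $m'=m+2L$, and let $P_K$ be the Taylor polynomial of $g_K$ of degree less than $m'$. Set
\[
\eta_K=CAe^{-cK}\big(2/(n\varrho_K)\big)^{m'}.
\]
Let $K_0\le n$ be the least $K$ with $n\varrho_K<2$. For $K<K_0$, Cauchy's estimates give $|g_K(\zeta)-P_K(\zeta)|\le\eta_K$. For $K\ge K_0$, they give $|P_K(\zeta)|\le\eta_K$. Finally, Lemmas \ref{lem:tail} and \ref{lem:J} give $n^{-2L}\sum_{|\la|\ge K_0}|J_\la(\Psi)|\le\eta_{K_0}$. By \eqref{eq:char},
\[
\Big|n^{-2L}Z\,\E[\Psi]-\sum_KP_K(\zeta)\Big|\le2\sum_K\eta_K\le CA(Cm')^{8m'}n^{-m'}.
\]
This is the stated bound, with the sum starting at $j=-2L$. The terms with $j<0$ vanish because $Z\,\E[\Psi]$ is bounded.
\end{proof}

We extend $\omega_j$ and $\phi^K$ linearly to combinations of monomials.

\begin{prop}\label{prop:smooth}
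Let $X\in M_d(\C)\otimes\C[\Lb]$ be self-adjoint, and let $\varphi,\psi$ be smooth functions on $\mathbb R$. Then $Z\,\E[\tr\varphi(X_N)\tr\psi(X_N)]$ has a symmetric expansion.
\end{prop}

\begin{proof}
Fix an order $s$. Constants may now depend on $X$ and $s$. Rescale $X=\sum A_i\otimes\ell_i$ so that $\sum\|A_i\|\le1$. Let $\mathsf T_q$ denote the Chebyshev polynomials, and put
\[
F=\tr\mathsf T_q(X_N)\,\tr\mathsf T_{q'}(X_N).
\]
Then $|F|\le1$. Moreover $F$ is a combination of monomials of length at most $L=C(q+q'+1)$, and its coefficients have $\ell^1$ norm at most $3^{q+q'}$.

Take $m=2sL^2$ and $P(z)=\sum_{j<m}\omega_j(F)z^j$. By Proposition \ref{prop:exp}, $|Z\,\E[F]-P(\zeta)|\le n^{-s}$ as soon as $n\ge CL^C$. In particular $|P(1/n)|\le C$ for these $n$. By Lemma \ref{lem:markov}, $|P|\le C$ on a disc of radius $\varrho=cL^{-C}$. Cauchy's estimates now give, for $j\le s$,
\[
|\omega_j(F)|\le C\varrho^{-j},\qquad\Big|Z\,\E[F]-\sum_{i<s}\omega_i(F)\zeta^i\Big|\le C(n\varrho)^{-s}.
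\]
The second bound is obtained for $n\varrho\ge2$. For $n\varrho<2$ it follows from the first.

Both bounds are polynomial in $q+q'$. The Chebyshev coefficients of $\varphi$ and $\psi$ decay faster than any power, so we can sum over $q$ and $q'$.
\end{proof}

\begin{lem}[Parity]\label{lem:parity}
Suppose that $F\ge0$ for every series and that $Z\,\E[F]$ has a symmetric expansion. If $s\ge0$ is an integer and $\E[F]=o(n^{-2s})$, then $\E[F]=O(n^{-2s-2})$.
\end{lem}

\begin{proof}
The coefficients of order at most $2s$ vanish. The next one vanishes for $\U$ and $\SU$ by definition. For the other two series, positivity forces $\omega_{2s+1}\ge0$ along $\SO$, and $\omega_{2s+1}\le0$ along $\Sp$.
\end{proof}

\section{Proof of Wilson loops convergence}\label{sec:proof}

From now on the areas are fixed, and constants may depend on the words under consideration. An event is called \emph{overwhelming} if its complement has probability $O(n^{-A})$ for every $A$.

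\subsection{Cutting along a non-separating loop}

Put $b=x_2$, $u=x_1^\sigma$ and $v=Sx_1$. The relation $R=1$ reads $bub^{-1}=v$. So $\Lb$ is an HNN extension of the free group $\Hb$ on the generators other than $b$. Likewise, $\Gamma$ is an HNN extension of the free group $\bar\Hb$ on $x_1,x_3,\dots,x_k$.

For $\alpha\in\{u,v\}$ and $h\in\C[\Hb]$, define
\[
E_\alpha(h)=\sum_{j\in\mathbb Z}\Phi(h\alpha^{-j})\alpha^j .
\]
Each element of the support of $h$ contributes at most one term, since $\alpha$ has infinite order in $\Gamma$. Consider a word
\[
w=h_0b^{\ve_1}h_1\cdots b^{\ve_m}h_m,\qquad h_i\in\C[\Hb],\quad\ve_i=\pm1 .
\]
Put $(\alpha_i,\beta_i)=(u,v)$ if $\ve_i=1$, and $(\alpha_i,\beta_i)=(v,u)$ otherwise. Thus $b^{\ve_i}\alpha_i=\beta_ib^{\ve_i}$. We call $w$ \emph{reduced} if $E_{\alpha_i}(h_i)=0$ whenever $1\le i<m$ and $\ve_{i+1}=-\ve_i$. We call it \emph{cyclically reduced} if $h_0=1$ and this also holds for $i=m$, with indices taken modulo $m$.

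The next lemma says that $\Phi$ is the trace of an HNN extension in the sense of Ueda \cite{Ueda}.

\begin{lem}\label{lem:HNN}
Under $\Phi$, the generators of $\Hb$ are free, the $x_i$ are Haar unitaries, and $y_i$ has law $\nu_{a_i}$. Moreover, $\Phi(w)=0$ for every reduced word with $m\ge1$.
\end{lem}

\begin{proof}
\emph{Step 1.} Suppose that $\Kb$ is generated by a family of lassos, one around each face of $\widetilde M$. We claim that this family is free under $\Phi$.

A finite subfamily is drawn in a finite connected subgraph $D$ that encloses the corresponding faces, and whose bounded faces are faces of $\widetilde M$. The plane punctured once in each bounded face of $D$ retracts onto $D$. This gives a retraction of $\Kb$ onto the loop group of $D$. It kills the lassos of the outer faces and sends the others to lassos. These images generate a free group whose rank equals their number, so they form a basis. That basis contains our subfamily, which proves the claim.

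\emph{Step 2.} Consider the Bass--Serre tree of $\Lb$, with vertices $g\Hb$ and edges joining $g\Hb$ to $gb\Hb$. The group $\Kb$ acts freely on its edges, and the quotient is the Bass--Serre tree of $\Gamma$. Lift this quotient to a subtree $\mathcal T$ containing the vertex $\Hb$. Then $\Kb$ is the free product of the stabilisers $\Kb_p=g_p(\Kb\cap\Hb)g_p^{-1}$, over the vertices $p=g_p\Hb$ of $\mathcal T$ \cite[I.4]{Ser}.

The group $\Kb\cap\Hb$ is generated by the $\gamma y_i\gamma^{-1}$ with $\gamma\in\bar\Hb$. The elements $g_p\gamma$ represent each element of $\Gamma$ exactly once. So Step 1 applies to the lassos $g_p\gamma y_i(g_p\gamma)^{-1}$. In particular, the subgroups $\Kb_p$ are free under $\Phi$.

It also follows that the $\gamma y_i\gamma^{-1}$ are free, with laws $\nu_{a_i}$, while $\Phi$ vanishes on $\Hb\setminus\Kb$. These properties determine $\Phi$ on $\Hb$. They are shared by the free product described in the statement, which proves the first assertion.

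\emph{Step 3.} The maps $E_\alpha$ respect the grading of $\C[\Lb]$ by $\Gamma$. We may therefore assume that each $h_i$ is homogeneous, and that $w$ has trivial degree.

Choose $s_i\in\Lb$ with the same degree as $h_0b^{\ve_1}\cdots h_{i-1}$, such that the edge from $s_i\Hb$ to $s_ib^{\ve_i}\Hb$ lies in $\mathcal T$. These edges form a closed walk $p_0,\dots,p_m$ in $\mathcal T$, starting at $\Hb$. We have $w=z_0\cdots z_m$, where
\[
z_0=h_0s_1^{-1},\qquad z_i=s_ib^{\ve_i}h_is_{i+1}^{-1}\quad(1\le i\le m),\qquad s_{m+1}=1,
\]
and $z_i\in\C[\Kb_{p_i}]$ for every $i$.

Suppose that the walk backtracks at $i$, that is, $p_{i-1}=p_{i+1}$. Then both $h'=s_{i+1}^{-1}s_ib^{\ve_i}$ and $b^{-\ve_{i+1}}h'b^{-\ve_i}$ lie in $\Hb$. Britton's lemma gives $\ve_{i+1}=-\ve_i$ and $h'\in\langle\alpha_i\rangle$. Hence $\Phi(z_i)=\Phi(h_ih')=0$.

Write each of the remaining $z_i$ as a scalar plus a centred element, and expand the product. A closed walk in a tree backtracks at least once, so every term contains a centred factor. Two consecutive centred factors are joined by a walk without backtracking, so they belong to different $\Kb_p$. Every term has trace zero by freeness.
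\end{proof}

\begin{lem}\label{lem:mix}
Let $P=h_1b^{\ve_2}h_2\cdots b^{\ve_p}h_p$, with $p\ge1$, and suppose that $b^{\ve_1}Pb^{\ve_{p+1}}$ is reduced. Then
\[
\sup_{i\in\mathbb Z}\big|\Phi\big(\alpha_1^{i}P\beta_{p+1}^{j}P^*\big)\big|\longrightarrow0\qquad\text{as }|j|\to\infty .
\]
\end{lem}

\begin{proof}
Write $\alpha=\alpha_p$, $\beta=\beta_{p+1}$ and $g_j=h_p\beta^jh_p^*$. It suffices to show that
\begin{equation}\label{eq:mix}
\sup_i|\Phi(\alpha^ig_j)|\to0 .
\end{equation}
Indeed, this is the statement when $p=1$. For $p\ge2$, it shows that the boundedly many non-zero coefficients of $E_\alpha(g_j)$ tend to zero. Replacing $g_j$ by $g_j-E_\alpha(g_j)$ turns $\alpha_1^iP\beta^jP^*$ into a reduced word, whose trace is zero.

Suppose first that $\alpha=\beta$, so that $E_\alpha(h_p)=0$. Let $\Hb_0$ be generated by $x_3,\dots,x_k,y_1,\dots,y_f$. Then $\Hb=\langle\alpha\rangle*\Hb_0$. Under $\Phi$, the element $\alpha$ is a Haar unitary free from $\Hb_0$; for $\alpha=v$ this uses $S\in\Hb_0$. So $\ker E_\alpha$ is spanned by the products
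\[
\alpha^{i_0}z_1\alpha^{i_1}\cdots z_q\alpha^{i_q},\qquad q\ge1,\quad i_1,\dots,i_{q-1}\ne0,
\]
with the $z_l\in\C[\Hb_0]$ centred. For large $|j|$, the element $\alpha^ig_j$ is a combination of such products, whatever $i$ is. Its trace is then zero.

If $\alpha\ne\beta$, it is enough to show that $\Phi(u^ihv^jh')\to0$ as $|i|+|j|\to\infty$, for fixed $h,h'\in\Hb$.

When $k\ge3$, the image of $v$ in the free group $\bar\Hb$ is cyclically reduced and contains $x_3$. The image of $u^ihv^jh'$ is then non-trivial for large $|i|+|j|$, and the trace vanishes.

When $k=2$, we have $T>0$. The word lies in $\Kb$ only if $\sigma i+j$ takes one particular value. In that case, write it in the free lassos $x_1^qy_lx_1^{-q}$. For all but boundedly many of $|j|$ consecutive values of $q$, the lassos of index $q$ appear in a single block $x_1^qS^{\pm1}x_1^{-q}$. By freeness, each such block factors out of the trace as $\Phi(S^{\pm1})=e^{-T/2}$. The trace is thus $O(e^{-T|j|/2})$.
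\end{proof}

\subsection{Loops within the cut surface}

\begin{lem}\label{lem:base}
For $h\in\Hb$ and every integer $s\ge1$, we have $\E|W_h-\Phi(h)|^{2s}=O(n^{-2s})$.
\end{lem}

\begin{proof}
The measure $\PP_0$ satisfies a Poincar\'e inequality with a constant independent of $N$. For the Haar factors, this is the spectral gap given by Lemma \ref{lem:tail}. For the heat kernel factors, it follows from non-negative Ricci curvature \cite[Ch.~4]{BGL}. Consequently, the centred $L^p$ norm of a Lipschitz function is at most $C_p$ times its Lipschitz constant \cite[Ch.~4]{BGL}. For $\tr h$, that constant is $O(1/n)$.

By asymptotic freeness for $\U(N)$ \cite{Voi,Bia}, together with Lemmas \ref{lem:hol} and \ref{lem:HNN}, we have $\E_0[\tr h]=\Phi(h)+O(1/n)$ in every series. Hence
\begin{equation}\label{eq:free}
\|\tr h-\Phi(h)\|_{L^p(\PP_0)}=O(1/n)\qquad(p<\infty).
\end{equation}
Taking $h=x_1^m$ shows that the variables $\Tr(x_1^m)$, $m\ne0$, have bounded moments. The universal character formulas then give $\|\chi_\la\|_{L^4(G)}\le C_K$ for $|\la|=K$.

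The function $F=|\tr h-\Phi(h)|^{2s}$ does not involve $b$. Integrating over $b$ gives
\[
J_\la(F)=\E_0\big[\overline{\chi_\la(u)}\chi_\la(v)F\big].
\]
Both $u$ and $v$ are Haar distributed under $\PP_0$. By H\"older's inequality and \eqref{eq:free}, $|J_\la(F)|\le C_Kn^{-2s}$ for $|\la|=K$.

For $\U(N)$, the weights of size $K$ with $|j(\la)|>n$ contribute less than any power of $1/n$, by Lemmas \ref{lem:tail} and \ref{lem:J}. So $\phi_F^K(\zeta)=O(n^{1-2s})$ for each fixed $K$, in every series. It follows that $\omega_j(F)=0$ for $j<2s-1$. Proposition \ref{prop:exp} gives $\E[F]=O(n^{1-2s})$, and Lemma \ref{lem:parity} improves this to $O(n^{-2s})$.
\end{proof}

\subsection{Arbitrary loops}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
We prove that $\|W_\ell-\Phi(\ell)\|_p=O(1/n)$ for all $p$, by induction on the number $m$ of letters $b^{\pm1}$ in $\ell$. The case $m=0$ is Lemma \ref{lem:base}.

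Let $m\ge1$. Permute the word cyclically so that $h_0=1$. Wherever $\ve_{i+1}=-\ve_i$, split off $E_{\alpha_i}(h_i)$ from $h_i$. The terms split off have fewer letters $b^{\pm1}$, since $b^{\ve_i}\alpha_ib^{-\ve_i}=\beta_i$. So it suffices to treat a cyclically reduced word
\[
w=b^{\ve_1}h_1\cdots b^{\ve_m}h_m .
\]
Here $\Phi(w)=0$ by Lemma \ref{lem:HNN}. Write $W=\tr w$.

\emph{The twist identity.} For $j\ge1$, put $\xi_j=u^j-u^{-j}-t_j$, where $t_j=\tr(u^j-u^{-j})$ for $\SU(N)$ and $t_j=0$ otherwise. This matrix lies in the Lie algebra, commutes with $u$, and has norm at most $4$. The flow $b\mapsto be^{\theta\xi_j}$ is continuous and preserves both $\PP_0$ and $R$. By \eqref{eq:cond}, it preserves $\PP$. Its generator $\partial_j$ therefore satisfies $\E[\partial_jF]=0$ for smooth $F$. It vanishes on $\Hb$, and
\[
\partial_jb^{\ve_i}=\ve_ib^{\ve_i}(\alpha_i^j-\alpha_i^{-j}-t_j).
\]
Let $w_j$ be the word obtained from $w$ by replacing $h_1$ with $\alpha_1^{-j}h_1$. For $2\le i\le m$, write $w=b^{\ve_1}P_ib^{\ve_i}Q_i$. Then $\partial_j\tr w_j=\ve_1W+r_j$, where
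\[
r_j=-\ve_1\tr w_{2j}-t_j\Big(\sum_i\ve_i\Big)\tr w_j+\sum_{i=2}^m\sum_{\eta=\pm1}\ve_i\eta\,\tr\big(b^{\ve_1}\alpha_1^{-j}P_ib^{\ve_i}\alpha_i^{\eta j}Q_i\big).
\]
Take $F=\tr(w_j)W^{s-1}\overline W^{s}$ and average over $1\le j\le q$. Since $W$ and $\partial_jW$ are bounded uniformly in $j$ and $N$, we get
\begin{equation}\label{eq:twist}
\E|W|^{2s}\le C\,\E\big[Y_q|W|^{2s-2}\big],\qquad Y_q=\Big|\frac1q\sum_{j\le q}r_j\Big|+\frac1q\sum_{j\le q}|\tr w_j|,
\end{equation}
where $C$ is independent of $q$ and $N$. The variable $Y_q$ is bounded.

\emph{The error is small.} We claim that for each $\delta>0$ there is $q$ such that $\{Y_q\le\delta\}$ is overwhelming.

Fix $q$. By Lemma \ref{lem:base}, the Gram matrix of $(\alpha_1^j)_{j\le2q}$ for the inner product $\tr(A^*B)$ has norm at most $2$ on an overwhelming event. On that event, Bessel's inequality gives $\sum_{j\le2q}|\tr w_j|^2\le C$. So the terms involving $\tr w_j$ and $\tr w_{2j}$ contribute $O(q^{-1/2})$ to $Y_q$.

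Each remaining term can be written in two ways:
\[
\tr\big(\alpha_1^{-j}P_i\beta_i^{\eta j}\cdot b^{\ve_i}Q_ib^{\ve_1}\big)=\tr\big(\alpha_i^{\eta j}Q_i\beta_1^{-j}\cdot b^{\ve_1}P_ib^{\ve_i}\big).
\]
Together, $P_i$ and $Q_i$ contain $m-2$ letters $b^{\pm1}$. Suppose that $P_i$ contains at most half of them; otherwise argue with $Q_i$ and the second expression. By Cauchy--Schwarz, the squared modulus of the average over $j$ is at most
\[
\frac C{q^2}\sum_{j,j'\le q}\tr\big(\alpha_1^{j'-j}P_i\,\beta_i^{\eta(j-j')}P_i^*\big).
\]
These words contain at most $m-2$ letters $b^{\pm1}$. By the induction hypothesis, replacing $\tr$ by $\Phi$ changes the expression by at most $1/q$ on an overwhelming event. The resulting number tends to zero as $q\to\infty$, by Lemma \ref{lem:mix}. This proves the claim.

\emph{Conclusion.} By \eqref{eq:twist}, for all $\delta,A>0$,
\[
\E|W|^{2s}\le C\delta\,\E|W|^{2s-2}+O(n^{-A}).
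\]
So if $\E|W|^{2s-2}=O(n^{2-2s})$, then $\E|W|^{2s}=o(n^{2-2s})$. By Proposition \ref{prop:exp} and Lemma \ref{lem:parity}, it follows that $\E|W|^{2s}=O(n^{-2s})$. Starting from $s=1$, we obtain this bound for all $s$. The induction on $m$ is complete.

We now know that $\omega_j(|W_\ell-\Phi(\ell)|^{2s})=0$ for $j<2s$ and every area vector. The error bound of Proposition \ref{prop:exp} depends on the areas only through $T$, and $|\Phi(\ell)|\le1$. This gives the uniformity in the areas. The expansion of moments follows on dividing by that of $Z$.
\end{proof}

\subsection{Operator norms}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Let $X$ be self-adjoint. Choose smooth functions $\varphi,\psi:\mathbb R\to[0,1]$ such that $\varphi=1$ outside $\spec(X)+(-\ve,\ve)$, $\psi=1$ on the support of $\varphi$, and $\psi=0$ on $\spec(X)$. Put
\[
U=\tr\varphi(X_N),\qquad V=\tr\psi(X_N).
\]
We have $\psi(X)=0$. Approximating $\psi$ by polynomials and using Theorem \ref{thm:trace}, we see that $\{V\le\delta\}$ is overwhelming for each $\delta>0$. On the other hand, if $U\ne0$ then some eigenvalue lies in the support of $\varphi$, so $V\ge1/(dn)$. Hence, for all $\delta,A>0$,
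\[
\E[UV]\le\delta\,\E[U]+O(n^{-A}),\qquad\E[U]\le dn\,\E[UV].
\]
By Proposition \ref{prop:smooth}, Lemma \ref{lem:parity} applies to both $U$ and $UV$.

Suppose that $\E[U]=O(n^{-2s})$, which is true for $s=0$. The first inequality gives $\E[UV]=o(n^{-2s})$, and parity improves this to $O(n^{-2s-2})$. The second inequality then gives $\E[U]=O(n^{-2s-1})$, and parity improves this to $O(n^{-2s-2})$. By induction, $\E[U]$ decays faster than any power of $1/n$. An eigenvalue outside $\spec(X)+(-\ve,\ve)$ forces $U\ge1/(dn)$, so the first assertion follows.

For general $X$, apply this to $X^*X$. The Borel--Cantelli lemma gives $\limsup\|X_N\|\le\|X\|$ almost surely. By Theorem \ref{thm:trace}, traces also converge almost surely. So for every $p$,
\[
\liminf\|X_N\|\ge(\tr\otimes\Phi)\big((X^*X)^p\big)^{1/2p}.
\]
The right-hand side tends to $\|X\|$ as $p\to\infty$, because $\Phi$ is faithful on $\mathcal A$.
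\end{proof}

\subsection{Rectifiable loops}

We use L\'evy's extension theorem \cite[Thm.~3.3.1]{Lev2}, whose application to master fields follows \cite{CDG}. It concerns a multiplicative function $H$ on piecewise geodesic paths, with values in a complete metric group in which translations and inversion are isometries. Suppose that $d(1,H_\ell)\le C\sqrt t$ for all short simple loops $\ell$, where $t$ is the area of the disc bounded by $\ell$. Then $H$ extends uniquely to a multiplicative function on rectifiable paths that is continuous for convergence with fixed endpoints.

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Any finite family of piecewise geodesic loops is contained in a map \cite{Lev2}. For such loops, the result follows from Theorems \ref{thm:trace} and \ref{thm:norm}.

Let $\ell$ be a simple loop bounding a disc of area $t\le T/2$. The density of $H_\ell$ is
\[
Z^{-1}p_t(g)\sum_\la\iota_\la d_\la^{1-k}e^{-(T-t)c_\la/2}\chi_\la(g),
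\]
which is at most $Cp_t(g)$ by Lemma \ref{lem:tail}.

Let $B_t$ be Brownian motion on $G$. By It\^o's formula, $B_t-1$ is the sum of a martingale $\mathcal M_t$ and a drift of norm at most $t$. For unit vectors $e,e'$, the martingale $\mathrm{Re}\langle\mathcal M_te,e'\rangle$ has bracket at most $2t/n$. It is therefore sub-Gaussian with that variance. Taking the maximum over a $\frac14$-net of the unit sphere, of cardinality at most $9^{2n}$, gives $\E\|\mathcal M_t\|\le C\sqrt t$. Hence $\E\|H_\ell-1\|\le C\sqrt t$, uniformly in $n\ge n_0$.

Apply the extension theorem to the group of sequences $(g_N)$ of $G$-valued random variables, with the distance $\sup_N\E\|g_N-g'_N\|$. For each $N$, the extension coincides with the Yang--Mills holonomy field, since both are continuous in probability. Given a rectifiable loop $\ell$, choose piecewise geodesic loops $\ell_m$ converging to it with fixed base point. Then
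\[
\sup_N\E\|H_{\ell_m}-H_\ell\|\longrightarrow0 .
\]
For large $m$, the loop $\ell_m$ is homotopic to $\ell$, and the lifts converge. So $\Phi(\ell_m)\to\Phi(\ell)$, and therefore $W_\ell\to\Phi(\ell)$ in probability.

Finally, let $X^m$ be obtained from $X$ by approximating each of its loops in this way. The convergence of traces just proved implies
\[
\|X-X^m\|\le\sup_N\E\|X_N-X^m_N\|,
\]
and the right-hand side tends to zero as $m\to\infty$. Since $\|X_N^m\|\to\|X^m\|$ in probability for each $m$, we conclude that $\|X_N\|\to\|X\|$ in probability.
\end{proof}

\end{document}
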